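# The Grothendieck–Serre conjecture over ramified regular rings: dimension three and reduction to principalization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grothendieck–Serre conjecture for every reductive group scheme over every regular semilocal domain of dimension two and every excellent one of dimension three. There is no restriction on ramification, residue characteristic or isotropy. In arbitrary dimension, we show that the full conjecture follows from principalization of ideals. We also prove it unconditionally, in every dimension, for classical and many exceptional groups in good residue characteristic. The main new tool is a descent theorem along blow-ups.

## 1. Introduction

Let $R$ be a regular semilocal domain with fraction field $K$, and let $G$ be a reductive $R$-group scheme. The Grothendieck–Serre conjecture says that a $G$-torsor which is trivial over $K$ is trivial. By twisting, its validity for all $G$ is equivalent to the injectivity, for all $G$, of

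$$H^1_{\text{ét}}(R,G)\longrightarrow H^1_{\text{ét}}(K,G). \tag{$*$}$$

### Known results

Petrov and Stavrova [PS] proved the conjecture for groups of type $F_4$ with trivial $f_3$ invariant, when $R$ contains an infinite perfect field. Fedorov and Panin [FP, Pa] later proved it whenever $R$ contains a field. After work of Česnavičius, Fedorov, Guo and Liu [Če1, ČF, GL], Liu [Li] proved it for all $R$ that are geometrically regular over a Dedekind ring. This includes all unramified regular local rings.

The ramified case remains. Typical rings are

$$\mathbb Z[x_1,\dots,x_d]_{(p,x_1,\dots,x_d)}/(p-f),\qquad f\in(x_1,\dots,x_d)^2,$$

whose special fibre has an arbitrary hypersurface singularity. The main cases known without a hypothesis on ramification are:

- tori [CTS];
- rings of dimension one, and hence Henselian local rings [Ni1, G1];
- quasi-split groups in dimension two, by Guo [G2], after Nisnevich [Ni2];
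- $\mathrm{SO}(q)$ when $2$ is invertible, by Tursunbaev [Tu];
- certain classical groups in low dimension, see [BFP].

The analogous injectivity in algebraic $K$-theory fails for ramified rings, already in dimension two [Fe, OA].

### New results

**Theorem A.** *Let $R$ be a regular semilocal domain. Assume that $\dim R\le 2$, or that $R$ is excellent of dimension $3$. Then $(*)$ is injective for every reductive $R$-group scheme $G$.*

For example, over such a ring two Albert algebras that are isomorphic over $K$ are isomorphic, whatever their invariants. A unit that is a reduced norm of an Azumaya algebra over $K$ is a reduced norm over $R$.

Say that $R$ *admits principalization* if every nonzero ideal of $R$ becomes invertible after a finite sequence of blow-ups of $\operatorname{Spec}R$ with regular, nowhere dense centres. This is a standard form of the resolution of singularities conjecture. We require neither normal crossings nor functoriality.

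**Theorem B.**

1. *If a regular semilocal domain $R$ admits principalization, then $(*)$ is injective for every reductive $G$.*
2. *If all regular local rings essentially of finite type over $\mathbb Z$ admit principalization, then the Grothendieck–Serre conjecture holds for all regular local rings.*

For semisimple $G$, let $S(G)$ be Serre's set of primes [Se, §2]. It is the union, over the types occurring in $G$, of the following sets:

| Type | Primes |
|---|---|
| $A_n$ | $2$ and the prime divisors of $n+1$ |
| $B_n,\ C_n,\ D_n\ (n\ge5),\ G_2$ | $2$ |
| $D_4,\ F_4,\ E_6,\ E_7$ | $2,3$ |
| $E_8$ | $2,3,5$ |

**Theorem C.** *Let $R$ be a regular local ring of any dimension, and let $G$ be a simply connected or adjoint semisimple $R$-group. Assume that the residue characteristic is not in $S(G)$. Assume that each simple factor of $G$ is classical and not trialitarian, or of type $G_2$, or quasi-split and not of type $E_8$. Then every generically trivial $G$-torsor is trivial.*

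Theorems A and C involve no conjectural hypothesis. We do not prove the full conjecture in dimension at least four: there Theorem B is a reduction.

### Method

We descend the torsor $P$ to a smooth $\mathbb Z$-scheme. We then try to map $\operatorname{Spec}R$ to a smooth $\mathbb Z$-scheme on which $P$ is still generically trivial, so that Liu's theorem applies. A compactification of $P$ gives such a map on an iterated blow-up of $\operatorname{Spec}R$. Theorem 5.3 says that the existence of such a map descends along the blow-up of any regular immersion.

In codimension two, the new target is a Hilbert scheme of rational curves. To make it smooth we must make the curves free. We achieve this by replacing the old target, keeping only a finite-order jet along the polar divisor of a trivialization. Higher codimension is then reduced to codimension two.

Free curves have been used to study torsors on curves over Henselian bases, for instance in [BS]. The reduction in Section 5 is in the spirit of Hironaka's smoothing of cycles and of [KV].

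## 2. Splitting schemes

Theorems A and B use the following results. The first two are from 2026 preprints.

**(L)** [Li, Theorem 1.2] Over a Noetherian semilocal ring that is flat and geometrically regular over a Dedekind ring, every generically trivial torsor under a reductive group scheme is trivial.

**(N)** [Na, Theorem 1.2] An isotrivial reductive group $G$ over a scheme $S$ is a fibrewise dense open subscheme of a smooth projective $S$-scheme $\overline G$, to which the left and right translation actions extend.

**(S)** [GL, Theorem 5.1] Let $C$ be a smooth affine curve over a normal semilocal domain $R$. If a torsor under a reductive $C$-group is trivial outside an $R$-finite closed subscheme, then its restriction to any section in $C(R)$ is trivial.

**(P)** Regular semilocal domains admit principalization if they have dimension at most two [SP, Tag 0AHH], or are excellent of dimension three ([CP1, Proposition 4.4], [CP2, §4]). In dimension two, one first divides the ideal by a greatest common divisor of its generators.

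**(A)** [Po] Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$.

For a semilocal ring $R$ with maximal ideals $\mathfrak m_i$, let $R(t)$ be the localization of $R[t]$ at the complement of $\bigcup_i\mathfrak m_i[t]$. It is semilocal and flat over $R$. The differences of distinct powers of $t$ are units in it.

**Lemma 2.1.** *Let $P$ be a torsor under a reductive group over a regular semilocal domain $R$. If $P_{R(t)}$ is trivial, then so is $P$.*

*Proof.* The torsor is trivial over $R[t,1/h]$ for some $h$ that is nonzero modulo every maximal ideal. So its pullback to $\mathbb P^1_R$ is trivial outside an $R$-finite closed subscheme $Z$ containing the section $\infty$. Choose an affine open $C\subset\mathbb P^1_R$ containing the finitely many closed points of $Z$. It contains $Z$. Apply (S) to the section $\infty$. ∎

**Lemma 2.2.** *Let $P$ be a torsor under a reductive group $G$ over a regular semilocal domain $R$. Then $(G,P)$ is pulled back from a pair $(G_B,P_B)$ over an integral smooth affine $\mathbb Z$-scheme $B$. We can arrange that $P_B$ is a dense open subscheme of a smooth projective $B$-scheme $\overline P$.*

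*Proof.* Over a normal Noetherian semilocal ring, reductive groups and their torsors split over finite étale covers [SGA3, XXIV, 4.1.5–4.1.6]. Let $G_0$ be the split form of $G$ over $\mathbb Z$. The outer monodromy group $\Phi\subset\operatorname{Out}(G_0)$ of $G$ is therefore finite. The pair $(G,P)$ is a twist of $(G_0,G_0)$ by a torsor under
$$\Gamma=G_0\rtimes(G_0^{\rm ad}\rtimes\Phi).$$
Embed $\Gamma$ in $\mathrm{GL}_{n,\mathbb Z}$. Since $\Gamma$ is an extension of a finite constant group by a reductive group, $B=\mathrm{GL}_n/\Gamma$ is smooth and affine. Every $\Gamma$-torsor over $R$ is pulled back from $B$, because $\mathrm{GL}_n$-torsors over $R$ are trivial.

Shrink $B$ around the images of the closed points of $\operatorname{Spec}R$, so that $G_B$ and $P_B$ split over a finite étale cover $B'\to B$. Using (N), put $\overline P=P_B\times^{G_B}\overline{G_B}$. It becomes smooth and projective over $B'$. By finite étale descent, it is a smooth projective $B$-scheme (compare [Če2, Proposition 6.2.4]). ∎

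**Conventions for the rest of Section 2 and Sections 3–5.** Fix a smooth affine $\mathbb Z$-scheme $B$, a reductive $B$-group $G$, and a $G$-torsor $P$. All schemes, morphisms and products are over $B$. We write $\Theta_M$ for the tangent bundle of $M$ relative to $B$. Inverse images of closed subschemes are scheme-theoretic, and *divisor* means effective Cartier divisor.

**Definition 2.3.** A *splitting scheme* is a smooth quasi-projective $B$-scheme $M$ such that $P$ is trivial at every generic point of $M$. A scheme is *admissible* if it has a morphism to a splitting scheme.

The scheme $\overline P$ of Lemma 2.2 is a splitting scheme, since a torsor is trivial over itself.

**Lemma 2.4.**

1. *If $M$ is a splitting scheme and $F\subset M$ is finite, then $P$ is trivial outside some divisor $D\subset M$ that misses $F$.*
2. *The torsor $P$ is trivial over every admissible semilocal affine scheme.*
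3. *A smooth quasi-projective $B$-scheme with an admissible dense open subscheme is a splitting scheme.*

*Proof.* Add the generic points of $M$ to $F$. The set $F$ lies in an affine open, and (L) applies to the semilocal ring of $M$ at $F$. So $P$ is trivial on an open $V\supset F$. By graded prime avoidance, some power of an ample line bundle has a section whose nonvanishing locus contains $F$ and lies in $V$. This proves (1).

For (2), apply (1) to the images of the closed points. For (3), apply (2) to the generic points. ∎

## 3. Two constructions

In Sections 3–5, $R$ is any Noetherian ring with a morphism $\operatorname{Spec}R\to B$. It need not be regular.

A *curve* in an $R$-scheme $W$ is a $k$-morphism $c:\mathbb P^1_k\to W_k$, where $k$ is a field over $R$. Vector bundles pulled back from $B$ are trivial on curves.

A vector bundle $\mathcal V$ on $\mathbb P^1_k$ is *nef* if its line bundle summands have nonnegative degree, or equivalently if $H^1(\mathcal V(-1))=0$. Extensions of nef bundles are nef. So is the target of a generically surjective map from a nef bundle.

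Given $\varphi:W\to M$ with $M$ smooth over $B$, a curve $c$ is *free for $\varphi$* if $c^*\varphi^*\Theta_M$ is nef.

### Extending a map from a divisor

**Lemma 3.1.** *Let $W$ be projective over $R$, let $Y\subset W$ be a divisor, and let $\varphi:Y\to M$ be a morphism to a smooth quasi-projective $B$-scheme. Then there exist*

- *a smooth quasi-projective $B$-scheme $N$ with a $B$-smooth divisor $N_1$,*
- *a smooth morphism $\rho:N_1\to M$,*
- *a morphism $\psi:W\to N$ with $\psi^{-1}(N_1)=Y$ and $\rho\circ\psi|_Y=\varphi$,*

*with the following two properties.*

(a) *The bundle $(\psi|_Y)^*\Theta_{N_1/M}$ is nef on every curve in $Y$.*

(b) *The bundle $\psi^*\Theta_N(-Y)$ is nef on every curve in $W$ not contained in $Y$.*

*Proof.* Fix an immersion $M\subset\mathbb P^q_B$. Choose an ample line bundle $A$ on $W$ such that $A|_Y\otimes\varphi^*\mathcal O(-1)$ is globally generated. This gives a lift
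$$\varphi':Y\to M'=M\times\mathbb P^r_B\qquad\text{with}\qquad \varphi'^*\mathcal O(1,1)\cong A|_Y.$$
Take $L=A^{\otimes j}$ with $j$ so large that $H^1(W,L(-Y))=0$ and that $L(-Y)$ and $L(-2Y)$ are globally generated.

Immerse $M'$ in $\mathbb P^m_B$ by $\mathcal O(j,j)$. The pullbacks of the coordinates to $Y$ extend to sections $x_0,\dots,x_m$ of $L$. Let $x_{m+1},\dots,x_l$ generate $L(-Y)\subset L$. Together these sections define $\psi_0:W\to\mathbb P^l_B$. The inverse image of the linear subspace $\mathbb P^m_B$ is $Y$, and $\psi_0|_Y=\varphi'$.

Hence $\psi_0$ lands in $\Omega=\mathbb P^l_B\setminus(\overline{M'}\setminus M')$. The scheme $M'$ is closed in $\Omega$, and $\psi_0^{-1}(M')=Y$. Let $\beta:N\to\Omega$ be the blow-up of $M'$, let $N_1$ be its exceptional divisor, and let $\rho$ be the composite $N_1\to M'\to M$. Since $Y$ is a divisor, $\psi_0$ lifts to a map $\psi:W\to N$ with $\psi^{-1}(N_1)=Y$ and $\rho\circ\psi|_Y=\varphi$.

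Let $\nu$ be the normal bundle of $M'$ in $\Omega$. By the Euler sequences, $\nu$ is a quotient of $\mathcal O(1)^{l+1}$, and $\Theta_{N_1/M'}$ is a quotient of $\beta^*\nu(-N_1)$. So the pullback of $\Theta_{N_1/M'}$ to $Y$ is a quotient of $L(-Y)^{l+1}|_Y$. The bundle $\Theta_{M'/M}$ is also globally generated. This proves (a).

The injection $\Theta_N\to\beta^*\Theta_\Omega$ has cokernel killed by the ideal of $N_1$. So there is a map $\beta^*\Theta_\Omega(-N_1)\to\Theta_N$ that is an isomorphism off $N_1$. It gives a map $L(-2Y)^{l+1}\to\psi^*\Theta_N(-Y)$ that is surjective off $Y$. This proves (b). ∎

### Torsors defined by jets

Let $Z$ be a divisor on a Noetherian scheme $V$. A *framed torsor* on $(V,Z)$ is a $G$-torsor on $V$ with a section over $V\setminus Z$. There is at most one isomorphism between two framed torsors, because $V\setminus Z$ is schematically dense. Thus framed torsors given étale locally glue as soon as they are isomorphic on overlaps.

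Fix a smooth quasi-projective $B$-scheme $M$, a divisor $D\subset M$, and $s\in P(M\setminus D)$.

**Lemma 3.2.** *There is an integer $n\ge2$, depending only on $(M,D,s)$, with the following property. Every morphism $u_0:nZ\to M$ with $u_0^{-1}(D)=Z$ determines a framed torsor $P[u_0]$ on $(V,Z)$, and:*

1. *the construction commutes with pullback along any morphism $V'\to V$ of Noetherian schemes under which $Z$ pulls back to a divisor;*
2. *if $u_0$ extends to $u:V\to M$ with $u^{-1}(D)=Z$, then $P[u_0]\cong(P_V,u^*s)$.*

*Proof.* Let $G'=\operatorname{Aut}_G(P)$, an affine $B$-group. Choose generators $y_i$ of its coordinate algebra that vanish on the identity section.

Cover $M$ by finitely many affine opens $\operatorname{Spec}A$ on which $D$ has an equation $f$. For each of them, let $\gamma\in G'(A_f\otimes_{\mathcal O(B)}A_f)$ be the element carrying $\mathrm{pr}_1^*s$ to $\mathrm{pr}_2^*s$. It is the identity on the diagonal. Hence, for an integer $k$ that works for all charts and all $i$,
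$$\gamma^*y_i\in(f\otimes f)^{-k}J,\qquad J=\ker(A\otimes_{\mathcal O(B)}A\to A).$$
Put $n=\max(2,2k)$.

Suppose that $u,v:V\to M$ agree on $nZ$ and satisfy $u^{-1}(D)=v^{-1}(D)=Z$. Near a point of $Z$ they land in a common chart. Let $z$ be a local equation of $Z$. The map $(u,v)^*$ sends $J$ into $(z^n)$, and sends $f\otimes f$ to a unit times $z^2$. So the functions $(u,v)^*\gamma^*y_i$ are regular, and $(u,v)^*\gamma$ extends across $Z$ as a section of $G'$. By uniqueness, these local extensions glue to an isomorphism
$$(P_V,u^*s)\cong(P_V,v^*s). \tag{3.1}$$

Now let $u_0$ be given. Since $M$ is smooth over $B$, the map $u_0$ extends to a map $u$ on an étale neighbourhood of any point of $Z$. There $(u^*f,z^n)=(z)$. As $n\ge2$, Nakayama's lemma gives $u^{-1}(D)=Z$ after shrinking. By (3.1), the framed torsors $(P,u^*s)$ glue with each other and with the trivial framed torsor on $V\setminus Z$. This defines $P[u_0]$. Both properties follow from (3.1). ∎

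## 4. Descent in codimension two

The next proposition makes new curves free while keeping free curves free.

**Proposition 4.1.** *Let $Y$ be projective over $R$, and let $\varphi:Y\to M$ be a morphism to a splitting scheme. Let $D\subset M$ be a divisor such that $P$ is trivial on $M\setminus D$ and $Z=\varphi^{-1}(D)$ is a divisor. Then there is a morphism $\varphi^+:Y\to M^+$ to a splitting scheme for which the following curves are free:*

- *all curves not contained in $Z$;*
- *all curves that are free for $\varphi$.*

*Proof.* Choose $s\in P(M\setminus D)$, and take $n\ge2$ from Lemma 3.2. Apply Lemma 3.1 to the divisor $nZ\subset Y$ and the map $\varphi|_{nZ}$. We get $\rho:N_1\to M$ and $\psi:Y\to N$ with $\psi^{-1}(N_1)=nZ$. Let $D_1=\rho^{-1}(D)$. It is a divisor on $N_1$, and $\psi^{-1}(D_1)=Z$.

*Step 1: a smooth modification of $N$.* Near a point of $D_1$, let $e$ be an equation of $N_1$ in $N$, and let $f$ be a function restricting to an equation of $D_1$ on $N_1$. The divisor $nD_1$ of $N_1$, viewed as a subscheme of $N$, is defined by the regular sequence $(e,f^n)$.

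Blow up this subscheme. Let $Q$ be the open subset of the blow-up on which the ideals $I_{N_1}$ and $I_{D_1}^{\,n}$ of $\mathcal O_N$ generate the same ideal. Let $b:Q\to N$ be the projection, and put $\Delta=b^{-1}(D_1)$. Then $Q\setminus\Delta\cong N\setminus N_1$.

At a point of $\Delta$ we have $(e)=(e,f)^n$. So $e$ generates the exceptional ideal, and $f^n=ve$ for some $v$. Moreover
$$(e,f)^n=e\cdot(v,f^{n-1},ef^{n-2},\dots,e^{n-1}).$$
Since $e$ and $f$ vanish at the point and $n\geq 2$, this equals $(e)$ exactly when $v$ is a unit. Thus, near $\Delta$,
$$Q=\{e=uf^n\}\subset N\times\mathbb G_m,$$
where $u$ is the coordinate on $\mathbb G_m$.

Along $f=0$ the relative differential of $e-uf^n$ is $de$, which does not vanish. So $Q$ is smooth over $B$. The subscheme $\Delta$ is a divisor with equation $f$, and $b^{-1}(N_1)=n\Delta$.

Near $Z$, the function $\psi^*f$ generates $I_Z$ by Nakayama's lemma, and $\psi^*e$ generates $I_Z^n$. Hence $\psi$ lifts to $\chi:Y\to Q$, and $\chi^{-1}(\Delta)=Z$.

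*Step 2: freeness in $Q$.* Near $\Delta$, the bundle $\Theta_Q$ consists of the pairs $(\xi,\lambda\partial_u)$ with $\xi\in b^*\Theta_N$ and
$$\xi(e)-nuf^{n-1}\xi(f)=\lambda f^n.$$
We draw two consequences.

First, $\Theta_Q\to b^*\Theta_N$ is injective, and its image contains $b^*\Theta_N(-n\Delta)$. This gives a map $\psi^*\Theta_N(-nZ)\to\chi^*\Theta_Q$ that is an isomorphism off $Z$. By Lemma 3.1(b), every curve not contained in $Z$ is free for $\chi$.

Second, on $\Delta$ the equation reads $\xi(e)=0$. So there is an exact sequence
$$0\to\mathcal O_\Delta\to\Theta_Q|_\Delta\to(b|_\Delta)^*\Theta_{N_1}\to0. \tag{4.1}$$
The kernel is generated by $u\partial_u$. This generator is globally defined: changing $e$ and $f$ multiplies $u|_\Delta$ by a unit pulled back from $D_1$, again because $n\ge2$.

Suppose a curve lies in $Z$ and is free for $\varphi$. Then $\Theta_{N_1}$ is nef on it, by Lemma 3.1(a) and the tangent sequence of $\rho$. By (4.1), the curve is free for $\chi$.

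*Step 3: the splitting scheme.* The map $u_0=\rho\circ b:n\Delta\to M$ satisfies $u_0^{-1}(D)=\Delta$. Lemma 3.2 gives a $G$-torsor $P'=P[u_0]$ on $Q$, trivial off $\Delta$. Since $u_0\circ\chi|_{nZ}=\varphi|_{nZ}$, the same lemma gives
$$\chi^*P'\cong P[\varphi|_{nZ}]\cong P_Y.$$

Let $M^+=\operatorname{Isom}_G(P',P_Q)$. It is smooth and affine over $Q$. On it $P\cong P'$, so it is a splitting scheme. The displayed isomorphism lifts $\chi$ to $\varphi^+:Y\to M^+$.

Finally, $\Theta_{M^+/Q}$ is the pullback of $\operatorname{Lie}\operatorname{Aut}_G(P)$ from $B$, so it is trivial on curves. Hence every curve that is free for $\chi$ is free for $\varphi^+$. ∎

**Proposition 4.2.** *Let $T$ be projective over $R$, and let $\pi:W\to T$ be the projectivization of a vector bundle of rank two. Let $Y\subset W$ be a divisor such that $\mathcal O(Y)$ has degree one on the fibres of $\pi$. If $Y$ is admissible, then so is $T$.*

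*Proof.* Let $\Sigma\subset T$ be the zero scheme of the section of $\pi_*\mathcal O(Y)$ that defines $Y$. Its points are the $t$ with $W_t\subset Y$.

*Step 1: we make these fibres free.* For a morphism $\varphi:Y\to M$ to a splitting scheme, put
$$\Sigma(\varphi)=\{t\in\Sigma: W_t\text{ is not free for }\varphi\}.$$
This set is closed, by semicontinuity of $H^1$. Choose $\varphi$ with $\Sigma(\varphi)$ minimal.

Suppose $t\in\Sigma(\varphi)$. By Lemma 2.4(1), $P$ is trivial outside a divisor $D\subset M$ that misses the images of the associated points of $Y$ and of the generic point of $W_t$. Then $\varphi^{-1}(D)$ is a divisor not containing $W_t$. Proposition 4.1 gives $\Sigma(\varphi^+)\subset\Sigma(\varphi)\setminus\{t\}$, contradicting minimality. So $\Sigma(\varphi)$ is empty.

*Step 2: we extend to $W$.* Apply Lemma 3.1 to $(W,Y,\varphi)$, obtaining $\psi:W\to N$ and $\rho:N_1\to M$.

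If $t\notin\Sigma$, then $\Theta_N$ is nef on $W_t$ by (b). If $t\in\Sigma$, then $\Theta_{N_1}$ is nef on $W_t$ by (a) and Step 1. So is $\Theta_N$, since the normal bundle of $N_1$ has degree one on $W_t$.

Choose a closed immersion $W\subset\mathbb P^l_R$. Replace $N$ and $N_1$ by their products with $\mathbb P^l_B$. The nefness statements persist, and $W\to N\times T$ is now a closed immersion. We obtain a morphism
$$T\to\operatorname{Hilb}(N/B),\qquad t\mapsto[W_t].$$

*Step 3: a neighbourhood of the image is a splitting scheme.* Consider the open subscheme of the Hilbert scheme that parametrizes smooth, geometrically connected curves $C$ of genus zero such that:

- $\mathcal O(N_1)$ has degree one on $C$;
- $H^1(C,\mathcal N_{C/N})=0$;
- if $C\subset N_1$, then $H^1(C,\mathcal N_{C/N_1})=0$.

Here normal bundles are taken in the fibres over $B$. The last condition is open, because it removes a closed subset of the closed subscheme $\operatorname{Hilb}(N_1/B)$.

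By Step 2, this open subscheme contains the image of $T$. Let $\mathcal H$ be its part with the finitely many Hilbert polynomials that occur on $T$. It is quasi-projective over $B$. Put $\mathcal H_1=\mathcal H\cap\operatorname{Hilb}(N_1/B)$.

By deformation theory [Ko, I.2], $\mathcal H$ and $\mathcal H_1$ are smooth over $B$. Their relative dimensions at $[C]$ are $h^0(\mathcal N_{C/N})$ and $h^0(\mathcal N_{C/N_1})$. For $[C]\in\mathcal H_1$, the sequence
$$0\to\mathcal N_{C/N_1}\to\mathcal N_{C/N}\to\mathcal O(N_1)|_C\to0$$
shows that these dimensions differ by two. Hence $\mathcal H\setminus\mathcal H_1$ is dense in $\mathcal H$.

Over $\mathcal H\setminus\mathcal H_1$, the universal curve meets $N_1$ in a relative divisor of degree one, that is, in a section. This gives morphisms
$$\mathcal H\setminus\mathcal H_1\to N_1\xrightarrow{\ \rho\ }M.$$
By Lemma 2.4(3), $\mathcal H$ is a splitting scheme. So $T$ is admissible. ∎

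## 5. Descent along blow-ups of regular immersions

Call a morphism $T'\to T$ of projective $R$-schemes *good* if admissibility of $T'$ implies admissibility of $T$. Composites of good morphisms are good. If a composite $T''\to T'\to T$ is good, then so is $T'\to T$.

A *flag of length $c$* in $T$ is a chain $T=H_0\supset H_1\supset\dots\supset H_c$ such that each $H_i$ is a divisor on $H_{i-1}$ whose line bundle is restricted from $T$.

**Lemma 5.1.** *For every flag of length $c\ge1$ in a projective $R$-scheme $T$, the morphism $\operatorname{Bl}_{H_c}T\to T$ is good.*

*Proof.* We induct on $c$. For $c=1$ the morphism is an isomorphism.

For $c\ge2$, let $H_2$ be cut out by a section $\sigma$ of $L|_{H_1}$, where $L$ is a line bundle on $T$. Pull back the sequence
$$0\to L(-H_1)\to L\to L|_{H_1}\to0$$
along $\sigma:\mathcal O_T\to L|_{H_1}$. We get an extension $\mathcal E$ of $\mathcal O_T$ by $L(-H_1)$, together with a map $\mathcal E\to L$.

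Locally, the two components of this map are an equation of $H_1$ and a lift of $\sigma$. They form a regular sequence defining $H_2$. So $T'=\operatorname{Bl}_{H_2}T$ is a divisor of fibre degree one in $\mathbb P(\mathcal E)$. By Proposition 4.2, $T'\to T$ is good.

Let $H_i'\subset T'$ be the inverse image of $H_i$ for $i\ge2$. The exceptional divisor $H_2'$ is a $\mathbb P^1$-bundle over $H_2$. By flatness, $H_2'\supset\dots\supset H_c'$ is a flag of length $c-1$ in $T'$. By induction, $\operatorname{Bl}_{H_c'}T'\to T$ is good. This morphism factors through $\operatorname{Bl}_{H_c}T$. ∎

For the rest of this section, assume that $R$ has finite dimension and contains an infinite set $\Lambda$ whose pairwise differences are units.

A section of a vector bundle is *regular* if its local components form a regular sequence at each of its zeros.

**Lemma 5.2.** *Let $Z\subset H$ be a regular closed immersion of Noetherian $R$-schemes, of codimension $r\ge1$, with ideal $I$. Let $L$ be a line bundle such that $I\otimes L$ is globally generated. Then $I\otimes L$ has a section that is a nonzerodivisor on $H$ and whose image in $(I/I^2)\otimes L$ is regular.*

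*Proof.* Let $x_1,\dots,x_m$ generate $I\otimes L$, with images $\bar x_i$ in $(I/I^2)\otimes L$. The universal section $\sum t_i\bar x_i$ on $\mathbb A^m_Z$ is regular. Let $V_0$ be its zero scheme.

Choose $\lambda_1,\dots,\lambda_m\in\Lambda$ successively, so that $t_i-\lambda_i$ is a nonzerodivisor on $V_{i-1}$, and put $V_i=V_{i-1}\cap\{t_i=\lambda_i\}$. Each associated point of $V_{i-1}$ excludes at most one value of $\lambda_i$. Regular sequences in Noetherian local rings can be permuted, so $\sum\lambda_i\bar x_i$ is regular.

An associated point $\eta$ of $H$ is not in $Z$. So $\sum t_ix_i(\eta)$ is a nonzero linear polynomial over $k(\eta)$. Requiring it to stay nonzero after each substitution excludes at most one more value for each $\eta$ at each step. Then $\sum\lambda_ix_i$ is also a nonzerodivisor. ∎

We need a standard fact about strict transforms. Let $\Sigma\subset Z\subset T$ be regular closed immersions, with $\Sigma$ of positive codimension in $Z$. Locally write
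$$I_Z=(z_1,\dots,z_c),\qquad I_\Sigma=(z_1,\dots,z_c,a_1,\dots,a_r)$$
with regular sequences. Let $e$ be a local equation of the exceptional divisor $E\subset\operatorname{Bl}_\Sigma T$.

The $z_i/e$ and $a_k/e$ are homogeneous coordinates on the projective bundle $E\to\Sigma$. So $e,z_1/e,\dots,z_c/e$ is a regular sequence at each common zero. Permuting it shows that the $z_i/e$ form a regular sequence, and that $e$ is a nonzerodivisor on their zero scheme. That zero scheme is therefore the strict transform $Z'=\operatorname{Bl}_\Sigma Z$. Thus $Z'$ is regularly immersed of codimension $c$, and
$$I_Z\,\mathcal O_{\operatorname{Bl}_\Sigma T}=I_{Z'}\cdot\mathcal O(-E). \tag{5.1}$$

**Theorem 5.3.** *Let $T$ be projective over $R$, and let $Z\subset T$ be a regular closed immersion of constant codimension $c\ge1$. If $\operatorname{Bl}_ZT$ is admissible, then so is $T$.*

*Proof.* We induct on $\delta=\dim Z$, for all $T$ and $c$ simultaneously. The empty centre is trivial.

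Suppose that $\Sigma\subset Z$ is regularly immersed of constant positive codimension. Put $T'=\operatorname{Bl}_\Sigma T$ and $Z'=\operatorname{Bl}_\Sigma Z$. By induction, $T'\to T$ is good. By (5.1), there is a $T$-morphism $\operatorname{Bl}_{Z'}T'\to\operatorname{Bl}_ZT$. Also $\dim Z'\le\delta$. So we may replace $(T,Z)$ by $(T',Z')$, and we may do so repeatedly.

We claim that for each $j\le c$, after such replacements, there is a flag $H_1\supset\dots\supset H_j$ such that $Z$ is regularly immersed in $H_j$ with codimension $c-j$. This is clear for $j=0$.

Assume the claim for some $j<c$, and put $r=c-j$. Apply Lemma 5.2 to $Z\subset H_j$, with $L$ a sufficiently ample line bundle on $T$. Let $x$ be the resulting section. Let $\Sigma\subset Z$ be the zero scheme of its image in the twisted conormal bundle. It is empty or regularly immersed of codimension $r$. Locally on $H_j$ we have
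$$I_Z=(z_1,\dots,z_r),\qquad x=\sum_k a_kz_k,\qquad I_\Sigma=(z_1,\dots,z_r,a_1,\dots,a_r).$$

Blow up $\Sigma$. By (5.1) applied to $\Sigma\subset H_i\subset H_{i-1}$, the strict transforms $H_i'$ form a flag in $T'$. Their line bundles are the old ones twisted by $\mathcal O(-E)$.

On $H_j'$, the section $x$ induces the section
$$x'=x/e^2=\sum_k(a_k/e)(z_k/e)$$
of $L(-2E)$. It is a nonzerodivisor, since it agrees with $x$ off the divisor $E\cap H_j'$.

The $z_k/e$ form a regular sequence defining $Z'$ in $H_j'$. At every point of $Z'$, some $a_k/e$ is a unit. So $x'$ is part of a regular sequence defining $Z'$. Taking $H_{j+1}'=\{x'=0\}$ proves the claim for $j+1$.

For $j=c$, the subscheme $Z$ is open and closed in $H_c$. Hence $\operatorname{Bl}_{H_c}T\to T$ factors through $\operatorname{Bl}_ZT$. Lemma 5.1 finishes the proof. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem B(1).* By twisting, it suffices to show that a torsor $P$ with a point $s\in P(K)$ is trivial. Choose $B$ and $\overline P\subset\mathbb P^m_B$ as in Lemma 2.2. Write $s=(f_0:\dots:f_m)$ with $f_i\in R$.

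Principalize the ideal $(f_0,\dots,f_m)$ by a sequence of blow-ups
$$X_r\to\dots\to X_0=\operatorname{Spec}R.$$
We may take the centres to be connected. They are then regularly immersed of constant positive codimension. The point $s$ extends to a morphism $X_r\to\mathbb P^m_B$. It lands in $\overline P$ because $X_r$ is integral. Thus $X_r$ is admissible.

Make the flat base change $R\to R(t)$. It preserves blow-ups and regular immersions. The ring $R(t)$ satisfies the hypothesis of Theorem 5.3, with $\Lambda=\{t^i\}$. Applying that theorem $r$ times shows that $\operatorname{Spec}R(t)$ is admissible.

By Lemma 2.4(2), $P_{R(t)}$ is trivial. By Lemma 2.1, $P$ is trivial. ∎

*Proof of Theorem B(2).* Let $R$ be regular local, and let $P$ be trivial over $R[1/f]$ with $f\ne0$. By (A), the data $G$, $P$, $f$ and the trivialization descend to a regular local ring $R_0$ essentially of finite type over $\mathbb Z$. The descended element $f$ is nonzero, so the descended torsor is generically trivial. Apply (1) to $R_0$. ∎

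*Proof of Theorem A.* Combine Theorem B(1) with (P). ∎

## 7. Good residue characteristic

We use three further results.

**(G)** (Gabber [IT, Theorem 2.4]) An integral scheme that is flat, separated and of finite type over $\mathbb Z[1/\ell]$ has a projective alteration of degree prime to $\ell$ with regular source.

**(T)** (Tits; see [Se, §2]) Let $G$ be absolutely almost simple over a field, and let $\ell\notin S(G)$. Then every $G$-torsor becomes trivial over a finite extension of degree prime to $\ell$.

In characteristic zero, (T) extends to all simply connected or adjoint groups. To see this, pass to the fixed field of an $\ell$-Sylow subgroup of the absolute Galois group, and apply Shapiro's lemma to the simple factors.

**(Bl)** (Black [Bl]) Let $G$ be simply connected or adjoint over a field of characteristic not $2$, with simple factors as in Theorem C. Then a $G$-torsor with a zero-cycle of degree one is trivial.

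For $\ell=2$, the following argument is Tursunbaev's [Tu, Lemma 2.1], which develops a construction of Panin and Pimenov [PP].

**Lemma 7.1.** *Let $R$ be a Noetherian local domain with infinite residue field $k$ and fraction field $K$. Let $M$ be smooth and projective over $R$, of constant relative dimension. Suppose there is an $R$-morphism $Y\to M$, where $Y\to\operatorname{Spec}R$ is a projective local complete intersection morphism of virtual relative dimension zero and $\deg Y_K$ is prime to $\ell$. Then there is such a $Y$ that is finite and flat over $R$.*

*Proof.* Embed $Y$ in $M'=M\times_R\mathbb P^n_R$. This is a regular immersion of codimension $c=\dim(M'/R)$, and we may assume $c\ge1$. Let $\widetilde M=\operatorname{Bl}_YM'$, with exceptional divisor $E$. It is a local complete intersection over $R$ of virtual relative dimension $c$, and
$$\dim\widetilde M_k\le\max(c,\ \dim Y_k+c-1).$$

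Choose a line bundle $L$ on $M'$ that is an $\ell$-th power and such that $L(-E)$ is globally generated. Choose $c$ sections of $L(-E)$ successively. Require each to be nonzero at the associated points of the preceding zero scheme and at the generic points of its closed fibre.

Their common zero scheme $Y'$ maps to $M$ and is a local complete intersection of virtual relative dimension zero. Moreover
$$\deg Y'_K=(L_K^c)-\deg Y_K\equiv-\deg Y_K\pmod\ell,\qquad \dim Y'_k\le\max(0,\dim Y_k-1).$$

After finitely many repetitions, $Y_k$ is finite, so $Y$ is finite over $R$. Its $c$ local equations then form a regular sequence on the smooth closed fibre $M'_k$. Hence $Y$ is flat. ∎

*Proof of Theorem C.* Let $P$ be a generically trivial torsor. Take $B$ and $\overline P$ from Lemma 2.2. That construction uses exactly the outer monodromy group of $G$. So the decomposition into simple factors descends to $B$, and non-trialitarian factors stay non-trialitarian.

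Replace $B$ by a suitable affine open in the scheme of Borel subgroups of the product of those factors that are quasi-split over $R$. Now $G_B$ satisfies the hypothesis on simple factors over every field over $B$.

As in the proof of Theorem B(2), we may assume that $R$ is essentially of finite type over $\mathbb Z$, with the same residue characteristic. By (L), we may assume that it has mixed characteristic.

Each $\ell\in S(G)$ is invertible in $R$. Apply (G) to a model of the closure of a $K$-point in $\overline P_R$. We get a regular projective $R$-scheme mapping to $\overline P_R$, generically finite of degree prime to $\ell$. Since it and $R$ are regular, it is a local complete intersection over $R$ of virtual relative dimension zero.

By Lemma 7.1 over $R(t)$, there is a finite flat local complete intersection
$$Y_\ell\subset(\overline P\times\mathbb P^{n_\ell})_{R(t)}$$
of degree $d_\ell$ prime to $\ell$. Finite local complete intersections are unobstructed. So $Y_\ell$ defines an $R(t)$-point of the $B$-smooth locus of $\operatorname{Hilb}^{d_\ell}(\overline P\times\mathbb P^{n_\ell}/B)$.

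Take the product over $B$ of these smooth loci, for $\ell\in S(G)$. Let $M$ be the component that receives $\operatorname{Spec}R(t)$. Its function field $F$ has characteristic zero.

For each $\ell\in S(G)$, the universal subscheme gives a closed point of $\overline P_F$ of degree prime to $\ell$. By Lemma 2.4(2), $P$ is trivial over the residue field of that point. By (T), $P_F$ also has a point of degree prime to each $\ell\notin S(G)$. Hence $P_F$ has a zero-cycle of degree one, and it is trivial by (Bl).

Thus $M$ is a splitting scheme and $\operatorname{Spec}R(t)$ is admissible. Lemmas 2.4(2) and 2.1 show that $P$ is trivial. ∎

## References

[BFP] E. Bayer-Fluckiger, U. First, R. Parimala, *On the Grothendieck–Serre conjecture for classical groups*, J. London Math. Soc. 106 (2022).

[Bl] J. Black, *Zero cycles of degree one on principal homogeneous spaces*, J. Algebra 334 (2011).

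[BS] M. Bruneaux, F. Scavia, *Comb smoothing and local triviality of homogeneous spaces over a relative curve*, arXiv:2607.02014.

[Če1] K. Česnavičius, *Grothendieck–Serre in the quasi-split unramified case*, Forum Math. Pi 10 (2022).

[Če2] K. Česnavičius, *Problems about torsors over regular rings*, arXiv:2201.06424.

[ČF] K. Česnavičius, R. Fedorov, *Unramified Grothendieck–Serre for isotropic groups*, preprint, 2023.

[CP1] V. Cossart, O. Piltant, *Resolution of singularities of threefolds in positive characteristic I*, J. Algebra 320 (2008).

[CP2] V. Cossart, O. Piltant, *Resolution of singularities of arithmetical threefolds*, J. Algebra 529 (2019).

[CTS] J.-L. Colliot-Thélène, J.-J. Sansuc, *Principal homogeneous spaces under flasque tori: applications*, J. Algebra 106 (1987).

[Fe] N. Feld, *Finite-coefficient Gersten injectivity fails in ramified mixed characteristic*, arXiv:2608.05005.

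[FP] R. Fedorov, I. Panin, *A proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing infinite fields*, Publ. Math. IHÉS 122 (2015).

[G1] N. Guo, *The Grothendieck–Serre conjecture over semilocal Dedekind rings*, Transform. Groups 27 (2022).

[G2] N. Guo, *Grothendieck–Serre for quasi-split groups over two-dimensional regular local rings*, arXiv:2611.29864.

[GL] N. Guo, F. Liu, *Grothendieck–Serre for constant reductive group schemes*, arXiv:2301.12460.

[IT] L. Illusie, M. Temkin, *Gabber's modification theorem (log smooth case)*, Astérisque 363–364 (2014), Exposé X.

[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[KV] J. Kollár, C. Voisin, *Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension*, Ann. of Math. 200 (2024).

[Li] F. Liu, *The unramified Grothendieck–Serre conjecture*, arXiv:2609.20015.

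[Na] A. Nath, *Compactification of reductive group schemes*, arXiv:2601.22462.

[Ni1] Ye. Nisnevich, *Espaces homogènes principaux rationnellement triviaux et arithmétique des schémas en groupes réductifs sur les anneaux de Dedekind*, C. R. Acad. Sci. Paris 299 (1984).

[Ni2] Ye. Nisnevich, *Rationally trivial principal homogeneous spaces, purity and arithmetic of reductive group schemes over extensions of two-dimensional regular local rings*, C. R. Acad. Sci. Paris 309 (1989).

[OA] OpenAI, *An integral degree-three Gersten counterexample*, preprint, 2026, github.com/openai/math.

[Pa] I. Panin, *Proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing a field*, Izv. Math. 84 (2020).

[Po] D. Popescu, *On a question of Swan*, with an appendix by K. Česnavičius, Algebr. Geom. 6 (2019).

[PP] I. Panin, K. Pimenov, *A variant of the Levine–Morel moving lemma*, J. Math. Sci. 219 (2016).

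[PS] V. Petrov, A. Stavrova, *Grothendieck–Serre conjecture for groups of type $F_4$ with trivial $f_3$ invariant*, arXiv preprint, 2009.

[Se] J.-P. Serre, *Cohomologie galoisienne: progrès et problèmes*, Astérisque 227 (1995).

[SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes*, Lecture Notes in Math. 151–153.

[SP] *The Stacks Project*.

[Tu] A. Tursunbaev, *The Colliot-Thélène conjecture on the isotropy of quadratic forms*, arXiv:2612.04284.
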